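# Eigenpairs from adaptive perturbations: The matrix-vector complexity of the non-Hermitian eigenproblem

Claude

*Autonomous unpublished manuscript*

## Abstract

How many matrix-vector products does it take to compute an eigenpair of an $n\times n$ matrix $A$ to backward error $\varepsilon$? For symmetric matrices, the answer $\Theta(1/\varepsilon)$ has been known since the 1980s. For general matrices, convergence bounds involve spectral gaps and eigenvector conditioning, and smoothed analysis replaces these quantities by polynomials in $n$.

We answer the question for arbitrary matrices by letting the perturbation adapt to the input. The deterministic complexity is $(1+o(1))/\varepsilon^2$, independently of the dimension and whether or not products with $A^*$ are allowed. With randomness but without $A^*$, it is $\Theta(\min\{1/\varepsilon^2,\sqrt{\log n}/\varepsilon\})$. With both, it is $1/\varepsilon$ up to a power of $\log(1/\varepsilon)$. Finally, $\Theta(\log(n)/\varepsilon)$ products with $A$ are necessary and sufficient if the eigenvalue must nearly attain the spectral radius.

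## 1 Introduction

Large eigenvalue problems are usually solved by methods that access the matrix only through matrix-vector products (*matvecs*). For symmetric matrices, their worst-case cost is well understood. Kuczyński [Kuc86] showed that $\Theta(1/\varepsilon)$ Krylov steps are needed to reach an eigenpair with residual $\varepsilon$, and Chou [Cho87] extended the lower bound to all deterministic matvec algorithms. Kuczyński and Woźniakowski [KW92] gave gap-free bounds for the largest eigenvalue from a random start.

No comparable theory is available for non-Hermitian matrices. Convergence bounds for Arnoldi's method depend on the separation of the spectrum and on measures of nonnormality [BER04]. Without such assumptions, its Ritz values can behave arbitrarily [DM12]. Understanding Ritz values is among the themes of a recent list of open problems [A+26].

The main way to remove spectral assumptions has been *smoothed analysis*. A small random perturbation makes the gaps and the eigenvector conditioning polynomial in $n$ [BGKS23], and this can now also be done deterministically [Col26]. It suits dense algorithms, which depend on these quantities only logarithmically. It also yields a matvec algorithm for estimating the spectral radius [SSZ24]. For isolating an eigenvector by a Krylov method, however, an inverse polynomial gap gives only a bound polynomial in $n$.

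Dereziński, Mahoney, Meyer, and Musco [DMMM26], building on [DNR26], recently showed that linear system solvers can do far better than smoothed analysis suggests. Their key idea is that backward error permits an *adaptive* perturbation, chosen after the input has been seen. In a Krylov method, this means that the polynomial may depend on the instance and need only be good in a weighted $L_2$ sense. It can then be a bump, which approximates no particular function.

We apply this idea to eigenproblems, which [DMMM26] does not treat. Let $\|A\|_2\le1$. For $x\ne0$, call $(\lambda,x)$ an *$\varepsilon$-eigenpair* if
$$
(A+\Delta)x=\lambda x\quad\text{for some }\Delta\text{ with }\|\Delta\|_2\le\varepsilon .
$$
Can an $\varepsilon$-eigenpair of every matrix be found with a number of matvecs that depends only on $\varepsilon$? Does nonnormality change the rate? Do randomness and the adjoint help?

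## 2 Our Contributions

Following [DEM26], an algorithm is *one-sided* if it can query $x\mapsto Ax$, and *two-sided* if it can also query $x\mapsto A^*x$. Our findings are as follows.

**1. A universal deterministic rate.** Every Krylov subspace of dimension about $1/\varepsilon^2$ contains an $\varepsilon$-eigenvector, for every matrix and every starting vector. This is optimal, including the leading constant.

**2. Randomness alone helps only in moderate dimension.** A random start reduces the cost to $\sqrt{\log n}/\varepsilon$. No one-sided algorithm beats the better of these two rates, even on normal matrices.

**3. Randomness and the adjoint together recover the symmetric rate.** Two-sided randomized algorithms need $1/\varepsilon$ matvecs, up to logarithms of $1/\varepsilon$.

We now state these results. Throughout, $n\ge2$ and $0<\varepsilon\le1/2$, and $\varepsilon_0>0$ is a universal constant.

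### 2.1 Contribution 1: Deterministic algorithms

**Theorem 2.1 (Deterministic complexity).** *For every $A$ with $\|A\|_2\le1$, an $\varepsilon$-eigenpair can be found with $\lceil\varepsilon^{-2}+2\varepsilon^{-1}\rceil$ one-sided deterministic matvecs. If $n\ge2\varepsilon^{-4}$, every deterministic two-sided algorithm needs at least $\varepsilon^{-2}-1$ matvecs in the worst case.*

To our knowledge, this is the first matvec bound for the general eigenpair problem that depends on $\varepsilon$ alone. It contrasts with linear systems, where deterministic algorithms need $\Omega(n)$ matvecs to reach constant backward error [DMMM26], and where dimension-free bounds use additional structure [DNR26, CEMMU26].

The algorithm minimizes the residual over all $\lambda$ and all $x$ in a Krylov subspace. This is the rule studied in [Kuc86]. It is closely related to refined Ritz vectors [Jia97] and to pseudospectra of the rectangular Arnoldi matrix [TT96]. Our contribution is the convergence guarantee.

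### 2.2 Contribution 2: Randomized one-sided algorithms

**Theorem 2.2 (One-sided randomized complexity).** *An $\varepsilon$-eigenpair can be found with probability $0.9$ using*
$$
O\big(\min\{\varepsilon^{-2},\ \varepsilon^{-1}\sqrt{\log n}\}\big)
$$
*one-sided matvecs. If $\varepsilon\le\varepsilon_0$ and $n\ge\varepsilon^{-3}$, this is optimal up to a constant factor among one-sided algorithms with success probability $2/3$, even for normal matrices.*

In applications, one often wants an eigenvalue of large modulus. Let $\rho(A)$ denote the spectral radius.

**Theorem 2.3 (Dominant eigenpairs).** *An $\varepsilon$-eigenpair with $|\lambda|\ge(1-\varepsilon)\rho(A)$ can be found with probability $0.9$ using $O(\log(n)/\varepsilon)$ one-sided matvecs. This is optimal in the same sense as in Theorem 2.2.*

The number $|\lambda|$ is then the exact spectral radius of a matrix within distance $\varepsilon$ of $A$. If $|\lambda|\le\rho(A)$, rescale $A$. Otherwise, use the continuity of $\rho$ on the segment from $A$ to $A+\Delta$. Compared with the estimate of [SSZ24], we add no noise, we also return an eigenvalue and its eigenvector, and we prove a matching lower bound.

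### 2.3 Contribution 3: Randomized two-sided algorithms

**Theorem 2.4 (Two-sided randomized complexity).** *An $\varepsilon$-eigenpair can be found with probability $0.9$ using $O(\varepsilon^{-1}\log^5(1/\varepsilon))$ two-sided matvecs, for every $n$. If $\varepsilon\le\varepsilon_0$ and $n\ge\varepsilon^{-3}$, every algorithm with success probability $2/3$ needs $\Omega(1/\varepsilon)$ matvecs, even for unitary matrices.*

Thus, in high dimension, neither randomness nor the adjoint improves the rate $1/\varepsilon^2$ by itself, while together they give a nearly quadratic speedup. We leave open the logarithmic gap in Theorem 2.4 and the two-sided version of Theorem 2.3.

## 3 Preliminaries

We work over $\mathbb C$ in exact arithmetic. All inputs satisfy $\|A\|\le1$, where $\|\cdot\|$ is the Euclidean or operator norm. A Gaussian vector has independent complex Gaussian entries with mean $0$ and variance $1$. We write $f\lesssim g$ if $f\le Cg$ for a universal constant $C$. The closed disc with center $c$ and radius $h$ is $\mathbb D(c,h)$.

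The smallest $\Delta$ with $(A+\Delta)x=\lambda x$ is $(\lambda x-Ax)x^*/\|x\|^2$. Hence the backward error of $(\lambda,x)$ is
$$
\operatorname{berr}(A,\lambda,x)=\frac{\|Ax-\lambda x\|}{\|x\|}.
$$

Let $\mathcal K_k=\operatorname{span}\{b,Ab,\dots,A^{k-1}b\}$. After $k$ matvecs we know an orthonormal basis $Q$ of $\mathcal K_k$ and the product $AQ$. The least backward error in $\mathcal K_k$ at a given $\lambda$ is $\sigma_{\min}(AQ-\lambda Q)$, so optimizing over $\lambda$ takes no further matvecs. This function of $\lambda$ is $1$-Lipschitz, and a grid search minimizes it to accuracy $\delta$ with $O(nk^2)+\operatorname{poly}(k/\delta)$ operations.

We use two standard results.

**Imported Lemma 3.1 (Monomials; [SV14, Thm. 3.3]).** *For all positive integers $j$ and $d$, some real polynomial of degree at most $d$ approximates $y^j$ on $[-1,1]$ with error at most $2e^{-d^2/(2j)}$.*

**Imported Lemma 3.2 (Gaussian matrices; see [Ver18, §4.6]).** *With probability at least $1-2e^{-s^2}$, all singular values of a $d\times t$ Gaussian matrix with $d\ge t$ are within $C(\sqrt t+s)$ of $\sqrt d$.*

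## 4 Technical overview

### 4.1 One-sided upper bounds

The analysis of symmetric systems in [DMMM26] chooses a polynomial according to the spectral measure of $(A,b)$. A nonnormal matrix has no spectral measure. We obtain a substitute by averaging over the *argument of the eigenvalue*. This cancels all inner products between distinct powers and leaves only the numbers $a_j=\|A^jb\|^2$.

For each radius $r$, we consider the distribution on $\{0,\dots,k\}$ with weights $r^{2j}/a_j$. From it we build a bump-shaped sequence of coefficients, whose backward error is at most $r$ divided by the standard deviation of the distribution. So if the method fails, all these distributions have small variance.

The variance is also the rate at which the mean moves as $\log r^2$ increases. The mean must travel from $0$ to $k$, which forces $k\lesssim\varepsilon^{-2}$. For a random start, the $a_j$ are nearly submultiplicative, and this gives a contradiction much sooner.

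### 4.2 The two-sided upper bound

Given $z$, a polynomial in $(A-z)^*(A-z)$ of degree about $1/\varepsilon$ finds an $\varepsilon$-eigenvector, provided that a $\operatorname{poly}(\varepsilon)$ fraction of the singular values of $A-z$ are small. The difficulty is to find such a $z$, since a grid has $\varepsilon^{-2}$ points.

We show that an unsuccessful attempt still reveals the value at $z$ of a regularized log-determinant. This function is the logarithmic potential of a probability measure that concentrates near the good points. A discretized Jensen formula then lets us locate a good point by subdivision, as in classical root-finding, using polylogarithmically many attempts.

### 4.3 Lower bounds

We hide a model matrix behind a unitary change of basis and reveal the basis gradually, as in [Cho87, CDLLN24, DMMM26]. This confines the output to a block Krylov subspace. On that subspace, our main hard matrices act as weighted shifts with increasing weights, which have no good approximate eigenvectors. The deterministic example is the truncated creation operator of the harmonic oscillator.

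## 5 Upper bounds for one-sided algorithms

Fix $b\ne0$ and $k\ge1$, and let $a_j=\|A^jb\|^2$. If $a_k=0$, the last nonzero vector $A^jb$ is an exact eigenvector in $\mathcal K_k$. So assume that $a_0,\dots,a_k>0$. For $u\in\mathbb R$, define
$$
Z(u)=\sum_{j=0}^k\frac{e^{uj}}{a_j},\qquad
\pi_u(j)=\frac{e^{uj}}{a_jZ(u)},\qquad
\Lambda(u)=\log Z(u).
$$
The distribution $\pi_u$ has mean $\Lambda'(u)$ and variance $\Lambda''(u)>0$. The mean increases from $0$ to $k$ as $u$ runs over $\mathbb R$.

### 5.1 An adaptive bump polynomial

**Lemma 5.1 (From variance to backward error).** *For every $u$, there are $\lambda$ with $|\lambda|^2=e^u$ and a nonzero $x\in\mathcal K_k$ such that*
$$
\operatorname{berr}(A,\lambda,x)^2\le \frac{e^u}{\Lambda''(u)}.
$$

*Proof.* Write $r=e^{u/2}$, $\pi=\pi_u$, $Z=Z(u)$, $\bar\jmath=\Lambda'(u)$, and $V=\Lambda''(u)$. Define
$$
c_j=\sum_{i\le j}\pi(i)(\bar\jmath-i).
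$$
(Up to division by $\pi(j)$, this is the discrete Stein kernel of $\pi$.) Then $c_{-1}=c_k=0$ and
$$
\sum_{j=0}^{k-1}c_j=\sum_{i=0}^k\pi(i)(\bar\jmath-i)(k-i)=V .
$$
For $|\lambda|=r$, let $x_\lambda=\sum_{j=0}^{k-1}c_j\lambda^{-j}A^jb$. Since $c_{j-1}-c_j=\pi(j)(j-\bar\jmath)$,
$$
(A-\lambda)x_\lambda=\lambda\sum_{j=0}^k\pi(j)(j-\bar\jmath)\,\lambda^{-j}A^jb .
$$

Let $\lambda/r$ be a uniformly random $(k+1)$-st root of unity. When we expand the squared norms, all cross terms have mean zero. Using $a_jr^{-2j}=1/(Z\pi(j))$ and Cauchy–Schwarz,
$$
\mathbb E\|(A-\lambda)x_\lambda\|^2=\frac{r^2V}{Z},\qquad
\mathbb E\|x_\lambda\|^2=\frac1Z\sum_{j=0}^{k-1}\frac{c_j^2}{\pi(j)}\ge\frac{V^2}{Z}.
$$
Thus $\|(A-\lambda)x_\lambda\|^2-(r^2/V)\|x_\lambda\|^2$ has nonpositive mean. It vanishes whenever $x_\lambda=0$, and not all $x_\lambda$ are zero. So it is nonpositive for some $\lambda$ with $x_\lambda\ne0$. ∎

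Call $u$ *empty* if there is no $\varepsilon$-eigenpair with $x\in\mathcal K_k$ and $|\lambda|^2=e^u$. We claim that
$$
u\text{ empty}\quad\Longrightarrow\quad \Lambda''(u)<\frac{e^u}{\varepsilon^2}\quad\text{and}\quad\Lambda''(u)\le\frac4{\varepsilon^2}.\tag{1}
$$
The first bound follows from Lemma 5.1, and it implies the second when $r=e^{u/2}\le2$. When $r>2$, every pair with $|\lambda|=r$ has backward error at least $r-1$. The lemma then gives $\Lambda''(u)\le r^2/(r-1)^2\le4$.

### 5.2 An arbitrary starting vector

*Proof of the upper bound in Theorem 2.1.* Suppose that every $u$ is empty, and take $e^u=1+\varepsilon$. Integrating the first bound in (1) from $-\infty$ gives
$$
\Lambda'(u)<\frac{1+\varepsilon}{\varepsilon^2}.
$$
Since $\|A\|\le1$, we have $a_{j+1}\le a_j$, and so $\pi_u(j)\le\pi_u(j+1)/(1+\varepsilon)$. It follows that $\pi_u(\{j\le k-i\})\le(1+\varepsilon)^{-i}$ for all $i\ge1$. Summing over $i$ gives
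$$
k-\Lambda'(u)\le\frac1\varepsilon .
$$
Adding the two bounds yields $k<\varepsilon^{-2}+2\varepsilon^{-1}$. For any $k$ at least this large, $\mathcal K_k$ therefore contains an $\varepsilon$-eigenvector. ∎

### 5.3 A random starting vector

Let $b$ be Gaussian, and put $R=20n$ and $L=\log(nR)$. We may assume that $k<n$, since $n$ matvecs reveal the whole matrix. We may also assume that $A^k\ne0$, since otherwise $\mathcal K_k$ contains an exact eigenvector with eigenvalue $0=\rho(A)$.

We have $\mathbb E a_j\le n\|A^j\|^2$. Also $a_j\ge\|A^j\|^2|\xi_j|^2$, where the standard complex Gaussian $\xi_j$ is the component of $b$ along a top right singular vector of $A^j$. Markov's inequality, the bound $\mathbb P[|\xi_j|^2\le1/R]\le1/R$, and a union bound show that with probability at least $0.9$,
$$
\frac{\|A^j\|^2}{R}\le a_j\le nR\,\|A^j\|^2\qquad\text{for }0\le j\le k.\tag{2}
$$
Assume (2) from now on. Since $\|A^{2j}\|\le\|A^j\|^2$, it implies that
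$$
a_0a_{2j}\le e^{4L}a_j^2\qquad\text{whenever }2j\le k.\tag{3}
$$
Let $u_1$ be the point where $\Lambda'(u_1)=k/3$.

**Lemma 5.2 (Empty intervals are costly).** *Let $k\ge24/\varepsilon$ and $s>0$. If every point of $[u_1-s,u_1+s]$ is empty, then*
$$
\frac{ks}{3}\le6L+\frac{4s^2}{\varepsilon^2}.
$$

*Proof.* By (1) and Chebyshev's inequality, $\pi_{u_1}$ gives mass at least $3/4$ to $(k/6,k/2)$. Some $j$ in this interval therefore has $\pi_{u_1}(j)\ge e^{-L}$. Probabilities are at most one, so
$$
e^{2L}\ge\frac{\pi_{u_1+s}(2j)\,\pi_{u_1-s}(0)}{\pi_{u_1}(j)^2}
=e^{2js}\cdot\frac{a_j^2}{a_0a_{2j}}\cdot e^{\,2\Lambda(u_1)-\Lambda(u_1+s)-\Lambda(u_1-s)} .
$$
The second factor is at least $e^{-4L}$ by (3). The third is at least $e^{-4s^2/\varepsilon^2}$ by (1). Take logarithms and use $2j\ge k/3$. ∎

*Proof of the upper bound in Theorem 2.2.* Take $k=\lfloor30\sqrt L/\varepsilon\rfloor+1$. If every $u$ were empty, Lemma 5.2 with $s=\varepsilon\sqrt L$ would give $k\le30\sqrt L/\varepsilon$, a contradiction. Use this algorithm or that of Theorem 2.1, whichever is cheaper. ∎

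*Proof of the upper bound in Theorem 2.3.* Take $k=\lfloor30L/\varepsilon\rfloor+1$. Among the $\varepsilon$-eigenpairs with $x\in\mathcal K_k$, return one with the largest $|\lambda|$. Such pairs exist by the previous proof, which settles the case $\rho(A)=0$.

Otherwise, let $u_0=2\log\rho(A)-\varepsilon$. If the algorithm fails, every $u\ge u_0-\varepsilon$ is empty, because for such $u$ we have $e^{u/2}\ge e^{-\varepsilon}\rho(A)\ge(1-\varepsilon)\rho(A)$. By (2) and $\|A^j\|\ge\rho(A)^j$,
$$
\pi_{u_0}(j)\le\frac{\pi_{u_0}(j)}{\pi_{u_0}(0)}=\frac{e^{u_0j}a_0}{a_j}\le nR^2e^{-\varepsilon j}.
$$
Splitting the mean at $j=4L/\varepsilon$ gives
$$
\Lambda'(u_0)\le\frac{4L}\varepsilon+k^2nR^2e^{-4L}\le\frac{5L}\varepsilon<\frac k3 .
$$
Hence $u_1>u_0$, and Lemma 5.2 applies with $s=\varepsilon$. It gives $k\le30L/\varepsilon$, a contradiction. ∎

## 6 Upper bound for two-sided algorithms

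In this section we prove the upper bound in Theorem 2.4. We do not optimize constants. Set
$$
\ell=\lceil\log_2(8/\varepsilon)\rceil,\qquad m_i=\tfrac12\,800^{-i},\qquad m=m_\ell,\qquad \eta=m^3,\qquad\nu=m^7 .
$$
Then $m\le\varepsilon/8$, $m<10^{-11}$, and $\log(1/m)\lesssim\log(1/\varepsilon)$. If $n<m^{-9}$, Theorem 2.2 already gives the claim. So assume that $n\ge m^{-9}$.

### 6.1 A potential

We use the regularized log-determinant from the theory of Brown measures [HS07],
$$
\varphi(z)=\frac1{2n}\sum_{i=1}^n\log\big(\sigma_i(A-z)^2+\eta^2\big).
$$
The next lemma is standard, and we include its proof for completeness.

**Lemma 6.1 (The underlying measure).** *We have $\varphi(z)=\int\log|z-w|\,d\mu(w)$ for a probability measure $\mu$ on $\mathbb C$ whose density satisfies*
$$
f(z)\le\frac{\eta^2}{\pi n}\sum_{i=1}^n\big(\sigma_i(A-z)^2+\eta^2\big)^{-2}.
$$
*The mass of $\mu$ outside $\mathbb D(0,2)$ is at most $2\eta^2$.*

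*Proof.* Let $Y=A-z$ and $G=Y^*Y+\eta^2I$. Differentiating gives
$$
\partial_z\partial_{\bar z}\log\det G=\operatorname{tr}\big[G^{-1}(I-YG^{-1}Y^*)\big]=\eta^2\operatorname{tr}\big[G^{-1}(YY^*+\eta^2I)^{-1}\big].
$$
So $f=\nabla^2\varphi/(2\pi)$ is nonnegative, and Cauchy–Schwarz gives the stated bound. In particular, $f(z)\le\eta^2/(\pi(|z|-1)^4)$ for $|z|>1$, and integrating this bounds the mass outside $\mathbb D(0,2)$.

The difference between $\varphi$ and the potential of $f$ is harmonic on $\mathbb C$. At infinity it equals $(1-\int f)\log|z|+o(1)$. The mean value property forces $\int f=1$, and the difference then vanishes by Liouville's theorem. ∎

### 6.2 Probing a point

Call $z$ *good* if at least $\nu n$ singular values of $A-z$ are at most $\varepsilon/2$.

**Lemma 6.2 (Probe).** *For $|z|\le3$, there is a procedure that uses $O(\varepsilon^{-1}\log(1/\varepsilon))$ matvecs and returns either an $\varepsilon$-eigenpair or a number. Except with probability $5m^2$, it returns an eigenpair if $z$ is good, and any number it returns is within $m^2$ of $\varphi(z)$.*

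*Proof.* Let $Y=A-z$, so that $Y^*Y$ has spectrum in $[0,16]$. Set
$$
J=\lceil160\,\varepsilon^{-2}\log(1/m)\rceil,\qquad\alpha=e^{-J\varepsilon^2/32}\le m^5 .
$$
By Imported Lemma 3.1, there are polynomials $q_1,\dots,q_J$ of degree $O(\varepsilon^{-1}\log(1/m))$ with
$$
|q_j(s)-(1-s/16)^j|\le\alpha^2\qquad\text{on }[0,16].
$$
Define $P=\frac12\big(\log16-\sum_{j=1}^Jq_j/j\big)$.

Draw a fresh Gaussian vector $g$ and compute $x=q_J(Y^*Y)g$. If $\|Yx\|<\varepsilon\|x\|$, return $(z,x)$. Otherwise, return $g^*P(Y^*Y)g/n$. Both computations use the stated number of matvecs.

*Case 1: $z$ is good.* We have $q_J\ge\alpha/2$ on $[0,\varepsilon^2/4]$ and $|q_J|\le2\alpha^2$ on $[\varepsilon^2,16]$. Consider the span of the right singular vectors of $Y$ with singular value at most $\varepsilon/2$. By Chebyshev's inequality, except with probability $5m^2$, the projection of $g$ onto this span has squared norm at least $\nu n/2$, and $\|g\|^2\le2n$. Expanding in singular vectors gives
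$$
\|Yx\|^2-\varepsilon^2\|x\|^2\le-\frac{3\varepsilon^2}4\cdot\frac{\alpha^2}4\cdot\frac{\nu n}2+16\cdot4\alpha^4\cdot2n\le\alpha^2n\,(128m^{10}-6m^9)<0 .
$$
So an eigenpair is returned.

*Case 2: $z$ is not good.* Recall that $\log s=\log16-\sum_{j\ge1}(1-s/16)^j/j$. For $s\in[\varepsilon^2/4,16]$, the terms with $j>J$ sum to at most
$$
\frac{64}{J\varepsilon^2}\,e^{-J\varepsilon^2/64}\le m^{5/2}.
$$
On the same interval, $\log(s+\eta^2)-\log s\le m^4$. Since $J\le m^{-3}$, the error from the $q_j$ is at most $\alpha^2(1+\log J)\le m^9$. Hence $P(s)$ is within $m^{5/2}$ of $\frac12\log(s+\eta^2)$ there.

On all of $[0,16]$, both functions are bounded in absolute value by $B=4\log(1/m)$. Fewer than $\nu n$ eigenvalues of $Y^*Y$ lie below $\varepsilon^2/4$, so
$$
\Big|\tfrac1n\operatorname{tr}P(Y^*Y)-\varphi(z)\Big|\le m^{5/2}+2B\nu\le m^2/2 .
$$
The estimate $g^*P(Y^*Y)g/n$ has mean $\frac1n\operatorname{tr}P(Y^*Y)$ and variance at most $B^2/n$. It deviates from its mean by more than $m^2/2$ with probability at most $4B^2/(nm^4)\le m^2$. ∎

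### 6.3 Weighing a disc

Let $\gamma=1/8000$, $p=\lceil8\gamma^{-1}\log(1/m)\rceil$, and $\omega=e^{2\pi i/p}$. For a uniformly random angle $\theta$, define
$$
T(c,h)=\frac1p\sum_{l=0}^{p-1}\Big[\varphi(c+2he^{i\theta}\omega^l)-\varphi(c+he^{i\theta}\omega^l)\Big].
$$

**Lemma 6.3 (Discrete Jensen formula).** *Let $W=\mu(\mathbb D(c,4h))$. Except with probability $8m^2$,*
$$
(\log2)\,\mu(\mathbb D(c,h))-\gamma W-2m^2\ \le\ T(c,h)\ \le\ W+2m^2 .
$$

*Proof.* For $r\in\{h,2h\}$ and $w\ne c$, multiplying over the roots of unity gives
$$
\frac1p\sum_l\log|c+re^{i\theta}\omega^l-w|=\log\max\{r,|w-c|\}+\frac1p\log\big|1-\varrho_w^{\,p}e^{i\theta_w}\big| .
$$
Here $\varrho_w=\min\{r/|w-c|,\ |w-c|/r\}$, and for each $w$ the angle $\theta_w$ is uniform. Integrate this identity against $\mu$. The first terms contribute to $T(c,h)$ an amount between $(\log2)\mu(\mathbb D(c,h))$ and $(\log2)\mu(\mathbb D(c,2h))$.

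It remains to bound the second term for each radius. Outside $\mathbb D(c,4h)$ we have $\varrho_w\le1/2$, and the contribution is at most $2^{1-p}\le m^2$ in absolute value.

Inside, the contribution is at most $WX/p$ in absolute value, where $X$ is the average of $\big|\log|1-\varrho_w^pe^{i\theta_w}|\big|$ under the normalized restriction of $\mu$. We have $|\sin\theta_w|\le|1-\varrho_w^pe^{i\theta_w}|\le2$. Convexity therefore gives
$$
\mathbb Ee^{X/2}\le\sqrt2+\mathbb E|\sin\theta|^{-1/2}\le4 .
$$
So $X\le\gamma p/2$ except with probability $4e^{-\gamma p/4}\le4m^2$. Add the errors for the two radii, and note that $\log2+\gamma<1$. ∎

### 6.4 The search

Let $h_i=2^{-i-1}$ and $c_0=0$. For $i=0,\dots,\ell-1$, put $h=h_{i+1}$ and do the following.

1. Take as candidates the points $c$ of the lattice $h\mathbb Z^2\subset\mathbb C$ with $|c|\le2+h$ and $|c-c_i|\le(9+5\log_2(1/m))h$.
2. For each candidate, draw a fresh angle and compute an estimate $\widehat T(c,h)$ of $T(c,h)$ using $2p$ probes.
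3. Let $c_{i+1}$ be a candidate with the largest estimate.

Finally, probe $c_\ell$. The algorithm stops as soon as any probe returns an eigenpair.

*Proof of the upper bound in Theorem 2.4.* All probed points satisfy $|z|\le3$. There are $O(\log^4(1/\varepsilon))$ probes, which gives the claimed cost. By a union bound, with probability at least $0.9$ no exceptional event of Lemma 6.2 or Lemma 6.3 occurs. Assume this, and assume that the algorithm reaches its final probe. Then every estimate satisfies the bounds of Lemma 6.3 with $4m^2$ in place of $2m^2$.

We show by induction that
$$
\mu(\mathbb D(c_i,4h_i))\ge m_i.\tag{4}
$$
For $i=0$ this follows from Lemma 6.1. Assume (4), and let $h=h_{i+1}$. The disc $\mathbb D(c_i,8h)$ is covered by at most $400$ discs of radius $h$ centered at lattice points within $9h$ of $c_i$. One of them has mass at least $m_i/400=2m_{i+1}$.

Call a lattice point $c$ *stable* if $\mu(\mathbb D(c,4h))\le800\,\mu(\mathbb D(c,h))$. If $c$ is not stable, the same covering argument finds a lattice point within $5h$ of $c$ whose disc of radius $h$ has more than twice the mass. The total mass is one, so after at most $\log_2(1/m)$ such moves we reach a stable point $c_\star$ with
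$$
\mu(\mathbb D(c_\star,h))\ge2m_{i+1}.
$$
This mass exceeds $2\eta^2$, so the disc meets $\mathbb D(0,2)$. Thus $c_\star$ is a candidate, and
$$
\widehat T(c_\star,h)\ge(\log2-0.1)\cdot2m_{i+1}-4m^2\ge1.18\,m_{i+1}-4m^2 .
$$
The estimate at $c_{i+1}$ is at least this large. The upper bound in Lemma 6.3 now gives $\mu(\mathbb D(c_{i+1},4h))\ge1.18\,m_{i+1}-8m^2\ge m_{i+1}$, which proves (4).

The last disc has radius $4h_\ell\le\varepsilon/4$, area less than one, and mass at least $m$. So it contains a point $z$ with $f(z)>m$. If fewer than $\nu n$ singular values of $A-z$ were at most $\varepsilon/4$, Lemma 6.1 would give
$$
f(z)\le\frac1\pi\Big(\frac{\nu}{\eta^2}+\frac{256\eta^2}{\varepsilon^4}\Big)\le\frac1\pi\Big(m+\frac{m^2}{16}\Big)<m .
$$
Singular values are $1$-Lipschitz in $z$, so $c_\ell$ is good. The final probe therefore returns an $\varepsilon$-eigenpair. ∎

## 7 Lower bounds

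### 7.1 Revealing a change of basis

Fix a matrix $D$ and an algorithm that makes at most $t$ queries. We construct the input $A=UDU^*$ while the algorithm runs. We maintain a subspace $\mathcal W$, initially zero, and an isometry $\Phi:\mathcal W\to\mathbb C^n$ that will be the restriction of $U^*$. A query $v$ is handled as follows.

1. If $v\notin\mathcal W$, extend $\Phi$ by sending the normalized component of $v$ orthogonal to $\mathcal W$ to a unit vector orthogonal to $\Phi(\mathcal W)$. We call this image a *fresh vector*. Enlarge $\mathcal W$ accordingly.
2. Let $y=D\Phi v$, or $y=D^*\Phi v$ for an adjoint query. If $y\notin\Phi(\mathcal W)$, extend $\Phi$ by sending a unit vector orthogonal to $\mathcal W$ to the normalized component of $y$ orthogonal to $\Phi(\mathcal W)$. Enlarge $\mathcal W$ again.
3. Answer $\Phi^{-1}y$.

We apply step 1 to the output $x$ as well, and then extend $\Phi$ to a unitary matrix $U^*$. All answers agree with $A=UDU^*$, and $\operatorname{berr}(A,\lambda,x)=\operatorname{berr}(D,\lambda,U^*x)$. By induction, $U^*x$ lies in the span of words of length at most $t$ in $D$ and $D^*$, applied to at most $t+1$ fresh vectors. For a one-sided algorithm, the words are powers of $D$.

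**Lemma 7.1 (Shifts with increasing weights).** *On $\mathbb C^{K+1}$, let $Se_j=w_{j+1}e_{j+1}$ for $0\le j<K$ and $Se_K=0$, where $w_j\ge0$. Put $w_0=0$. For every $\lambda$ and every $x\in\operatorname{span}\{e_0,\dots,e_{K-1}\}$,*
$$
\|(S-\lambda)x\|^2\ge\min_{0\le j<K}(w_{j+1}^2-w_j^2)\,\|x\|^2 .
$$

*Proof.* We have
$$
\|(S-\lambda)x\|^2-\|(S-\lambda)^*x\|^2=x^*(S^*S-SS^*)x=\sum_{j<K}(w_{j+1}^2-w_j^2)|x_j|^2 .\qquad∎
$$

### 7.2 Deterministic algorithms

*Proof of the lower bound in Theorem 2.1.* Let $K=\lceil\varepsilon^{-2}\rceil-1$ and $w_j=\sqrt{j/K}$, so that $\|S\|=1$. Let $D$ be the direct sum of $K$ copies of $S$ and a zero block. This is possible because $K(K+1)\le2\varepsilon^{-4}\le n$.

Suppose that $t\le K-1$. Choose each fresh vector to be $e_0$ in a copy not used before. It is orthogonal to $\Phi(\mathcal W)$, which lies in the copies already used. Then $U^*x$ is supported on the vectors $e_0,\dots,e_{K-1}$ of the copies. By Lemma 7.1, its backward error is at least $1/\sqrt K>\varepsilon$. So at least $K\ge\varepsilon^{-2}-1$ matvecs are needed. ∎

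### 7.3 Randomized algorithms

Now let $U$ be Haar distributed. It suffices to bound the success probability on this random input, with the algorithm's own randomness fixed.

Given $\Phi$, the remaining part of $U^*$ is a uniformly random isometry from $\mathcal W^\perp$ to $\Phi(\mathcal W)^\perp$. So the process of Section 7.1 generates the correct distribution if all its choices are uniform. In particular, we may generate each fresh vector by projecting a new Gaussian vector onto $\Phi(\mathcal W)^\perp$ and normalizing. For diagonal $D$, it follows that
$$
U^*x=\sum_{i=1}^{t+1}p_i(D)g_i ,\tag{5}
$$
where the $g_i$ are independent Gaussian vectors and the $p_i$ are polynomials in $z$ and $\bar z$ of degree at most $t$. For one-sided algorithms, they are polynomials in $z$ alone. The $p_i$ may depend on the $g_i$.

**Lemma 7.2 (Reduction to one polynomial).** *Let $z_1,\dots,z_N\in\mathbb D(0,1)$, with repetitions allowed, and let $n\ge CN(t+1+\log N)$ for a large enough constant $C$. Let $D$ be diagonal, with each $z_a$ assigned to $d$ or $d+1$ coordinates, where $d=\lfloor n/N\rfloor$. With probability $0.99$, simultaneously for all functions $p_i$,*
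$$
\frac d2\sum_{i,a}|p_i(z_a)|^2\le\Big\|\sum_ip_i(D)g_i\Big\|^2\le2d\sum_{i,a}|p_i(z_a)|^2 .
$$
*On this event, the output satisfies*
$$
\operatorname{berr}(A,\lambda,x)^2\ge\frac14\inf_p\frac{\sum_a|z_a-\lambda|^2|p(z_a)|^2}{\sum_a|p(z_a)|^2},
$$
*where $p$ ranges over the polynomials allowed in (5) that do not vanish at every $z_a$.*

*Proof.* Let $G_a$ consist of the rows of $[g_1\ \cdots\ g_{t+1}]$ assigned to $z_a$. By Imported Lemma 3.2 and a union bound, with probability $0.99$ all $G_a$ have squared singular values in $[d/2,2d]$. The corresponding block of $\sum_ip_i(D)g_i$ is $G_a(p_i(z_a))_i$, which proves the first claim. For the second, apply the first to both $p_i$ and $(z-\lambda)p_i$. ∎

*Proof of the lower bound in Theorem 2.2.* For a small constant $c\le1/9$, set
$$
M=\Big\lfloor\min\Big\{\frac{\log_2n}4,\ \frac{c^2}{4\varepsilon^2}\Big\}\Big\rfloor,\qquad t=\Big\lfloor\frac{c\sqrt M}{\varepsilon}\Big\rfloor .
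$$
For $\varepsilon\le\varepsilon_0$ we have $1\le M\le t$, and $t\gtrsim\min\{\varepsilon^{-2},\varepsilon^{-1}\sqrt{\log n}\}$. We show that $t$ one-sided matvecs do not suffice.

Use the $N=2^M(t+2)$ points
$$
e^{-|F|/(2t)}\,e^{2\pi il/(t+2)},\qquad F\subseteq\{1,\dots,M\},\quad 0\le l\le t+1 .
$$
Lemma 7.2 requires $n$ to exceed a constant multiple of $2^Mt^2$. Since $n\ge\varepsilon^{-3}$, we have $2^Mt^2\le c^2Mn^{11/12}\le2c^2n$, so this holds for small $c$.

Under the uniform measure on these points, the monomials $1,z,\dots,z^{t+1}$ are orthogonal, and $z^j$ has squared norm $((1+e^{-j/t})/2)^M$. In the normalized basis, multiplication by $z$ acts on polynomials of degree at most $t$ as the shift of Lemma 7.1, with $K=t+1$ and
$$
\log w_j^2=M\Big[\psi\Big(\frac jt\Big)-\psi\Big(\frac{j-1}t\Big)\Big],\qquad\psi(y)=\log(1+e^{-y}).
$$
On $[0,2]$ we have $\psi'\ge-1/2$ and $\psi''\ge1/10$. Hence
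$$
w_j^2\ge e^{-M/(2t)}\ge0.6\quad(1\le j\le t+1),\qquad
\log\frac{w_{j+1}^2}{w_j^2}\ge\frac M{10t^2}\quad(1\le j\le t).
$$
It follows that $w_{j+1}^2-w_j^2\ge0.06M/t^2$ for all $0\le j\le t$. By Lemmas 7.1 and 7.2, with probability $0.99$,
$$
\operatorname{berr}(A,\lambda,x)^2\ge\frac{0.015M}{t^2}>\frac M{81t^2}\ge\varepsilon^2 .\qquad∎
$$

*Proof of the lower bound in Theorem 2.3.* Let $t=\lfloor\log(n)/(100\varepsilon)\rfloor$. Let $D$ have the eigenvalue $1$ on its first coordinate. On the other $n-1$ coordinates, use Lemma 7.2 with the $(t+1)$-st roots of unity multiplied by $1-3\varepsilon$. The lemma applies for $\varepsilon\le\varepsilon_0$, because $t^2\le n^{2/3}\log^2n$.

Write $U^*x=(x_1,x')$. A correct output has $|\lambda|\ge1-\varepsilon$, so $\lambda$ is at distance at least $2\varepsilon$ from all eigenvalues other than $1$. This forces $\|x'\|^2\le\|x\|^2/4$, and so $|x_1|^2\ge3\|x'\|^2$.

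Let $E>0$ be the sum of the squared moduli of all coefficients of the $p_i$ in (5). By Markov's inequality, with probability $0.99$ the first entries of the $g_i$ have squared moduli summing to at most $100(t+1)$. With Cauchy–Schwarz and Lemma 7.2, we get that with probability $0.98$,
$$
|x_1|^2\le100(t+1)^2E,\qquad
\|x'\|^2\ge\frac n8(1-3\varepsilon)^{2t}E\ge\frac{n^{0.88}}8E .
$$
The last step uses $1-3\varepsilon\ge e^{-6\varepsilon}$. Since $t^2\le n^{2/3}\log^2n$ and $n\ge\varepsilon_0^{-3}$, these bounds are incompatible with a correct output once $\varepsilon_0$ is small. ∎

*Proof of the lower bound in Theorem 2.4.* Let $t=\lfloor1/(8\varepsilon)\rfloor$, and use Lemma 7.2 with the $(2t+2)$-nd roots of unity. The lemma applies because $n\ge\varepsilon^{-3}$ and $\varepsilon\le\varepsilon_0$.

On these points $\bar z=z^{-1}$, so an allowed polynomial has the form $p=\sum_{|j|\le t}\beta_jz^j$. The monomials $z^{-t},\dots,z^{t+1}$ are orthonormal under the uniform measure. The coefficients of $(z-\lambda)p$ are $y_j=\beta_{j-1}-\lambda\beta_j$, where both sequences are extended by zero. For $|j|\le t$, solving this recurrence from either end gives
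$$
\beta_j=\sum_{i=0}^{2t}\lambda^iy_{j+1+i}\quad\text{if }|\lambda|\le1,\qquad
\beta_j=-\sum_{i=0}^{2t}\lambda^{-i-1}y_{j-i}\quad\text{if }|\lambda|>1 .
$$
In both cases $\|\beta\|\le(2t+1)\|y\|$. By Lemma 7.2, with probability $0.99$ the backward error is at least $1/(4t+2)$, which exceeds $\varepsilon$ when $\varepsilon<1/4$. ∎

### AI Disclosure

This paper was written by an AI model and has not been refereed.
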